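\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BC{\mathbb C}\def\BT{\mathbb T}
\def\calT{\mathcal T}\def\calH{\mathcal H}\def\calC{\mathcal C}\def\calL{\mathcal L}
\def\calB{\mathcal B}\def\calI{\mathcal I}
\def\e{\mathbf e}\def\ii{\mathsf i}\def\sv{\mathsf v}
\def\vphi{\varphi}\def\z{\zeta}\def\s{\sigma}
\def\la{\langle}\def\ra{\rangle}

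\begin{document}
\title{Asymptotics of the Bonahon--Wong--Yang invariants in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine to all orders the asymptotics of the absolute value of the
Bonahon--Wong--Yang invariant of a pseudo-Anosov map whose layered triangulation
is geometric and satisfies a volume rigidity condition. The leading coefficient
is a state sum at a fourth root of unity, and the volume conjecture holds exactly
when this sum does not vanish. Every punctured surface of positive genus carries a
free semigroup of such maps, each of which has a power that satisfies the
conjecture. These results follow from a quantum modularity theorem for state sums
of cusped hyperbolic 3-manifolds. Its main ingredient is an exact reciprocity law,
which holds for every geometric triangulation.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

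\section{Introduction}

Bonahon--Wong--Yang~\cite{BWY1} attach a number $T_\vphi(q)$, defined up to a
phase, to a pseudo-Anosov (in short, pA) map $\vphi$ of a punctured surface, an
invariant character with puncture weights, and a root of unity $q$ of odd order.
Unless we say otherwise, the character is that of the hyperbolic structure on the
mapping torus $M_\vphi$ and the weights are trivial. Writing
$\e(x)=e^{2\pi\ii x}$, their conjecture is
\begin{equation}\label{VC}
\lim_{n\to\infty,\ n\text{ odd}}\ \frac1n\log|T_\vphi(\e(1/n))|
=\frac{\Vol(M_\vphi)}{4\pi}\,.
\end{equation}
Garoufalidis--Yu~\cite{GY1} identified the invariant of a once-punctured torus
bundle with the 1-loop invariant of~\cite{DG}. For the monodromies $LR$ and $LLR$
they found numerically a complete asymptotic expansion, of the form predicted by
the quantum modularity conjecture of Garoufalidis--Zagier~\cite{GZ}. They expect
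the same form on every punctured surface.

Equation~\eqref{VC} is proved for the figure-eight knot in~\cite{BWY2}, and
further torus bundles are announced in~\cite{BWY1}. Pandey~\cite{Pa} studies the
four-punctured sphere. Variants for the figure-eight knot are due to
Pandey--Wong~\cite{PW} and Baseilhac--Ben Aribi~\cite{BBA}. We know of no earlier
proof of~\eqref{VC} for a map of any other surface.

Call a geometric ideal triangulation \emph{rigid} if shapes that almost satisfy its
gluing equations, and whose volume is almost the hyperbolic volume or larger, must
be close to the geometric shapes (Definition~\ref{def.rigid}). Our main results
are the following.

\begin{theorem}\label{thm.1}
Suppose that $\vphi$ has a layered triangulation which is geometric and rigid.
There are explicit finite sums $\widetilde T_1,\widetilde T_3\ge0$, a real power
series $\Omega$ with $\Omega(0)>0$, and $\delta>0$ with the following property.
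Let $n\to\infty$ with $n\equiv i\bmod 4$. If $\widetilde T_i\ne0$, then
\begin{equation}\label{main}
|T_\vphi(\e(1/n))|\sim\widetilde T_i\,
\exp\Big(\frac{\Vol(M_\vphi)}{4\pi}\Big(n\pm\frac1n\Big)\Big)\,\Omega\Big(\frac2n\Big)
\end{equation}
to all orders in $1/n$. If $\widetilde T_i=0$, then
$T_\vphi(\e(1/n))=O(e^{(\Vol(M_\vphi)-\delta)n/4\pi})$. In particular,
\eqref{VC} holds if and only if $\widetilde T_1\widetilde T_3\ne0$.
\end{theorem}

The sign in~\eqref{main} depends on which of the two complex conjugate hyperbolic
characters is used. It is $-$ in the conventions of~\cite{GY1}.

\begin{theorem}\label{thm.2}
The mapping class group of every punctured surface of positive genus contains a
free semigroup of rank two whose elements are pA and satisfy the hypothesis of
Theorem~\ref{thm.1}. For each element $\vphi$ there is $m_0$ such
that~\eqref{VC} holds for $\vphi^m$ whenever $m$ is a positive multiple of $m_0$.
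\end{theorem}

Theorem~\ref{thm.1} is a special case of Theorem~\ref{thm.QM}, which needs no
fibration. The latter theorem and its proof have further consequences.

\begin{itemize}
\item \textbf{Quantum modularity.} For a rigid triangulation, Theorem~\ref{thm.QM}
gives the absolute value of the modular transformation law predicted in~\cite{GZ}
for the inversion $\tau\mapsto-1/\tau$. It covers every solution of the gluing
equations and every descendant. (For the Kashaev invariant of small knots,
quantum modularity was proved by Bettin--Drappeau~\cite{BD}.)

\item \textbf{Small manifolds.} A geometric triangulation with $N$ tetrahedra is
rigid if its volume exceeds $(N-1)v_3$, where $v_3=1.0149\ldots$ is the volume of
the regular ideal tetrahedron. This applies to the bundles $LR$ and $LLR$
of~\cite{GY1}, to the knots $4_1$, $5_2$ and $(-2,3,7)$ of~\cite{GZ}, and to every
manifold tiled by regular ideal tetrahedra.

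\item \textbf{Other characters.} The invariants of deformations of the hyperbolic
character have expansions with the same growth rate; see
Proposition~\ref{prop.trace}.

\item \textbf{A lower bound for all manifolds.} For every geometric triangulation,
rigid or not, the maximum of a fixed finite set of descendant state sums at
$\e(1/n)$ is at least $c\,e^{n\Vol(M)/2\pi}$ (Corollary~\ref{cor.lower}). By a
recent theorem of Ge~\cite{Ge}, every cusped hyperbolic 3-manifold has a geometric
triangulation.
\end{itemize}

The usual approach applies Poisson summation to the state sum and deforms a
contour for each Fourier mode. We use two exact identities instead. The first
(Section~\ref{sec.rec}) says that a Wronskian of the state sum at $\tau$ with an
Andersen--Kashaev state integral~\cite{AK} equals the state sum at $-1/\tau$. It is
motivated by the evaluation of one-dimensional state integrals at rational points
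by Garoufalidis--Kashaev~\cite{GK} and by the quadratic relations of~\cite{GZ}. The
integral decays at the rate of the volume, by the concavity argument
of~\cite{BGP}, and this forces the sums to grow. The second identity
(Section~\ref{sec.level}) relates the state sums at $1/t$ and $1/(t+1)$. It comes
from the cocycle property of Faddeev's quantum dilogarithm, whose role in quantum
modularity is explained in~\cite{GZ}. An argument in the style of
Poincar\'e--Perron then shows that all descendants are asymptotically proportional
(Section~\ref{sec.asy}).

We do not settle~\eqref{VC} for arbitrary pA maps. Both hypotheses of
Theorem~\ref{thm.1} are used, and we do not expect every geometric triangulation
to be rigid. Nor do we treat phases or exponentially small corrections.

\section{Invariants}

In this section we define the state sums and state the general theorem.

\subsection{Rigid triangulations}

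Let $\calT$ be an ideal triangulation, with $N$ tetrahedra, of an oriented cusped
hyperbolic 3-manifold $M$. Choose a shape parameter in each tetrahedron and a slope
on each cusp. Let $\Lambda=\BZ^N\times\BZ^N$, with elements $a=(a',a'')$, standard
basis $e_j,e_j^*$ and form $\la a,b\ra=a'\cdot b''-a''\cdot b'$. For a linear form
$\xi$ on $\Lambda$ we write $\xi'_j=\xi(e_j)$ and $\xi''_j=\xi(e_j^*)$. For
$z\in(\BC\setminus\{0,1\})^N$ put
\[
z^a=\prod_jz_j^{a'_j}(1-z_j)^{a''_j},\qquad \Vol(z)=\sum_jD(z_j),
\]
where $D$ is the Bloch--Wigner dilogarithm.

The gluing equation of an edge or of a slope has the form $z^l=\pm1$.
By~\cite{NZ,Ne}, these exponents $l$ span an isotropic sublattice of rank $N$. Let
$L$ be its saturation. We fix a symplectic basis $l_i,l_i^*$ of $\Lambda$ with
$l_i\in L$, and identify $d\in\BZ^N$ with $\sum d_il_i^*$.

Assume that $\calT$ is \emph{geometric}: the complete structure is given by shapes
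$p=(p_j)$ with $\Im p_j>0$. Define a real linear form $\alpha$ by
$2\pi\alpha'_j=\arg p_j$ and $2\pi\alpha''_j=\arg(1-p_j)$. For $l\in L$, the number
$p^l=\e(\alpha(l))$ is a root of unity. Fix an even $r>0$ with
$r\alpha(L)\subset\BZ$, and put $\sv=\Vol(M)/2\pi$. We have
\begin{equation}\label{jac}
\mathsf j:=\det\big(l'_{ij}(1-p_j)-l''_{ij}p_j\big)\ne0 .
\end{equation}
Indeed, if $l\in L\otimes\BC$ satisfies $l'_j(1-p_j)=l''_jp_j$ for all $j$, then
$0=\la l,\bar l\ra=2\ii\sum|l''_j|^2\Im\frac{p_j}{1-p_j}$, so $l=0$. Thus $p$ is a
reduced isolated solution of the equations $z^l=p^l$, $l\in L$.

\begin{definition}\label{def.rigid}
The triangulation $\calT$ is \emph{rigid} if every sequence of shapes $z$ such that
$z^l\to p^l$ for all $l\in L$ and $\liminf\Vol(z)\ge\Vol(M)$ converges to $p$.
\end{definition}

The condition mainly concerns sequences in which some shapes degenerate. It is
related to Luo's volume maximization on circle-valued angle structures~\cite{Luo}.

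\begin{lemma}\label{lem.rigid}
The triangulation is rigid if every limit point in $(\BC\mathbb P^1)^N$ of such a
sequence has all its coordinates in the upper half-plane. This holds if
$\Vol(M)>(N-1)v_3$.
\end{lemma}

\begin{proof}
At such a limit point, the angle sums at the $N$ edges are positive multiples of
$2\pi$ with total $2\pi N$. So the angles form an angle structure. By the theorem
of Casson and Rivin~\cite{FG}, the angles of $p$ are the unique maximum of the volume
on angle structures, so the limit point is $p$. A coordinate outside the upper
half-plane would give volume at most $(N-1)v_3$.
\end{proof}

\subsection{The state sums}

Let $\tau=k/n$ in lowest terms, with $n>0$, and let $\z=\e(\tau)$. The quantum torus
$\BT_\tau$ has basis $X^a$, $a\in\Lambda$, with
$X^aX^b=\e(\tau\la a,b\ra/2)X^{a+b}$. Put $x_j=X^{e_j}$ and $y_j=X^{e_j^*}$, so that
$x_jy_j=\z y_jx_j$. The unitary operators
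\[
W(a)g(j)=\e\big(\tau a'\cdot(j-a''/2)\big)\,g(j-a'')
\]
give an irreducible representation on $V=\ell^2((\BZ/n\BZ)^N)$.

Given $\s\in(\BC\setminus\{0,1\})^N$, choose $\xi$ with $\e(n\xi(a))=\s^a$ and let
$X^a$ act by $\e(\xi(a))W(a)$. Up to unitary isomorphism, this depends only on $\s$.
The equations $(x_i+y_i)\psi=\psi$ have the solution
\[
\psi=\bigotimes_i\psi_i,\qquad
\psi_i(j)=c_i\,\frac{\e(j\xi''_i)}{(\z\e(\xi'_i);\z)_j}\,,
\]
unique up to a scalar. Here $(x;\z)_j=(1-x)\cdots(1-\z^{j-1}x)$, with the usual
extension to $j<0$. We normalize by $\prod_{j\bmod n}|\psi_i(j)|=1$.

The operators $X^l$, $l\in L$, commute and have simple joint spectrum. For
$\kappa\in\Hom(L,\BC)$, the character $\e(\kappa)$ is an eigenvalue if and only if
\begin{equation}\label{adm}
\e(n\kappa(l))=(-1)^{nk\,l'\cdot l''}\s^l\qquad(l\in L).
\end{equation}

\begin{definition}
The state sum $J(\tau,\kappa,\s)$ is the norm of the orthogonal projection of $\psi$
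to the $\e(\kappa)$-eigenspace. It is zero if~\eqref{adm} fails.
\end{definition}

If the matrix $(l''_{ij})$ is invertible modulo $n$, the eigenvector is a Gaussian
and $J$ is the absolute value of an $N$-fold sum. Up to orientation conventions and
elementary prefactors, this sum is the 1-loop invariant of~\cite{DG}; compare
\cite[Def.~2.1]{GY1}. The \emph{descendants} are obtained by replacing $\kappa$ with
$\kappa+\tau\la a,\cdot\ra$.

Until the end of Section~\ref{sec.asy} we fix $k\ge1$, $\s$ and
$\mu\in\Hom(L,\BC)$, and put
\[
\kappa=\alpha+\tau\mu,\qquad J=J(\tau,\kappa,\s),\qquad
\widetilde J=J(-1/\tau,\kappa/\tau,\s).
\]
Condition~\eqref{adm} is the same for $J$ and $\widetilde J$. The number
$\widetilde J$ depends only on $n\bmod kr$.

\begin{theorem}\label{thm.QM}
Let $\calT$ be geometric and rigid, and let $n\to\infty$ in a residue class modulo
$kr$ prime to $k$. If $\widetilde J\ne0$, then
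\[
J\sim\widetilde J\,e^{\sv/\tau}\,\Omega(\tau)
\]
to all orders in $\tau$, where $\Omega\in\BR[[\tau]]$ does not depend on the residue
class and $\Omega(0)>0$. If $\widetilde J=0$, then $J=O(e^{(\sv-\delta)/\tau})$ for
some $\delta>0$.
\end{theorem}

For real $\mu$, the dependence of $\Omega$ on $k$ and $\s$ is made explicit
in~\eqref{Omega}.

\subsection{Faddeev's quantum dilogarithm}

For $0<\Re u<1+\tau$ let
\[
G_\tau(u)=\exp\Big(-\int_{\BR+\ii0}\frac{e^{us}}{(e^s-1)(e^{\tau s}-1)}\frac{ds}s\Big),
\qquad \Phi_\tau(u)=\frac1{G_\tau(u+\tau)} .
\]
We use the following standard properties~\cite{Fa,AK,GK,BGP}. The function $G_\tau$
is meromorphic, with poles in $(-\infty,0]$ and zeros in $[1+\tau,\infty)$, all lying
in $\BZ+\tau\BZ$. In closed substrips of the defining strip,
$\log|G_\tau(u)|=O(1+|\Im u|)$ locally uniformly in $\tau$. We have
\begin{gather}
G_\tau(u+\tau)=(1-\e(u))G_\tau(u),\qquad G_\tau(u+1)=(1-\e(u/\tau))G_\tau(u),
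\label{Gfe}\\
\Phi_\tau(u)=\frac{(\e(u+\tau);\e(\tau))_\infty}{(\e((u-1)/\tau);\e(-1/\tau))_\infty}
\qquad(\Im\tau>0),\label{Gprod}\\
\log|G_1(u)|=\frac{D(\e(u))}{2\pi}+(\Re u-1)\log|1-\e(u)|,\label{G1}\\
\log G_\tau(u)=-\frac{\Li_2(\e(u))}{2\pi\ii\tau}-\frac12\log(1-\e(u))+O(\tau)
\qquad(\tau\to0).\label{Gasy}
\end{gather}
The last estimate is uniform for $\Re u$ in a compact subset of $(0,1)$. Locally
uniformly in $u$, it extends to an expansion in all powers of $\tau$. Finally,
summing two geometric series under the integral gives
\begin{equation}\label{Gmult}
\prod_{i=0}^{n-1}\prod_{j=0}^{k-1}G_{k/n}\Big(u+\frac{i+j}n\Big)=G_1(nu).
\end{equation}

\section{A reciprocity law}\label{sec.rec}

In this section $\calT$ is geometric, but need not be rigid.

\subsection{Cocycles}

Let $U$ be an irreducible representation of $\BT_\tau$ on $V$ in which the monomials
act by unitary operators $U(a)$. Any symplectic basis $e_i,e_i^*$ of $\Lambda$ gives
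coordinates $a=(a',a'')$ and operators
\[
Y^ah(w)=\e\big(-a'\cdot(w-\tau a''/2)\big)\,h(w-\tau a'')
\]
on $\calH=L^2(\ii\BR^N)$. For imaginary $a$ they form the Schr\"odinger
representation. Hence the models of $\calH$ attached to different bases are
identified unitarily, up to a phase. For real $a$ they are positive and
self-adjoint. Let $\calH_R$ be their common domain for $|a|<R$. Its elements are
holomorphic in a tube of width proportional to $R\tau$, and decay exponentially in
smaller tubes.

The operators $\Theta^a=U(a)\otimes Y^a$ satisfy $\Theta^a\Theta^b=\Theta^{a+b}$. Let
$\omega$ be an $N$-cocycle of the group $\Lambda$ for this action, with values in
$V\otimes\calH_R$. The $Y^a$ do not preserve $\calH_R$, but we use only finitely many
values of $\omega$ and finitely many $a$, independent of $\tau$. So all that follows
is valid when $R$ exceeds a fixed constant.

The alternating sum
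$\omega[a_1,\dots,a_N]=\sum_\pi\operatorname{sgn}(\pi)\,\omega(a_{\pi1},\dots,a_{\pi N})$
is the value of $\omega$ on the fundamental cycle of a torus. It satisfies
\begin{equation}\label{koszul}
\sum_{i=0}^N(-1)^i(\Theta^{a_i}-1)\,\omega[a_0,\dots,\widehat{a_i},\dots,a_N]=0 .
\end{equation}
Two bases of one sublattice give the same value, up to sign and modulo the images of
the $\Theta^{a_i}-1$.

Call $w\in\BR^N$ \emph{diagonal} if $\e(w)$ is a joint eigenvalue of the $U(e_i)$.
The diagonal points form a coset of $\frac1n\BZ^N$. Let $\widetilde V$ be the space
of functions $g$ on this coset such that $g(w)$ lies in the $\e(w)$-eigenline and
$\Theta^{e_i^*}g=g$ for all $i$. Give it the norm
$\|g\|^2=\sum_{w\bmod\tau}\|g(w)\|^2$. It has dimension $k^N$, and the formulas
$\widetilde U(a)=Y^{-a/\tau}$ define on it an irreducible unitary representation of
$\BT_{-1/\tau}$.

Let $\tilde\omega(w)$ be the component of $\omega[e_1,\dots,e_N](w)$ in the
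$\e(w)$-eigenline. Taking this component kills the images of the $\Theta^{e_i}-1$.
By~\eqref{koszul}, $\tilde\omega$ therefore extends to an element of $\widetilde V$.

\begin{lemma}\label{lem.cocycle}
A change of symplectic basis changes $\tilde\omega$ by a unitary map that intertwines
the two representations $\widetilde U$.
\end{lemma}

\begin{proof}
It suffices to treat three kinds of generators of the symplectic group. An element of
$\mathrm{GL}_N(\BZ)$ acts by a linear change of the variable $w$. A shear fixing the
$e_i$ acts by multiplication by $\e(Q(w)/2\tau)$, with $Q$ an integral quadratic
form. This factor has absolute value $1$ both on $\ii\BR^N$ and on $\BR^N$. In these
two cases the same formula defines the required map on $\widetilde V$.

It remains to treat $(e_1,e_1^*)\mapsto(e_1^*,-e_1)$. We may restrict the other
variables to diagonal points and assume $N=1$. Then $A=\omega[e]$ and $B=\omega[e^*]$
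satisfy $(\Theta^{e^*}-1)A=(\Theta^e-1)B$. The change of model is
\[
h\mapsto\tau^{-1/2}\int_{\ii\BR}h(w)\,\e(-vw/\tau)\,|dw| .
\]
Let $v$ be diagonal for the new basis, and let $P_v$ project to the $\e(v)$-eigenline
of $U(e^*)$. The function $C=(\Theta^e-1)^{-1}A$ is meromorphic, with residue
$-\tilde\omega(w)/2\pi\ii$ at each diagonal point $w$ and no other poles. Since
$B=(\Theta^{e^*}-1)C$, the function $c(w)=\e(-vw/\tau)P_vC(w)$ satisfies
\[
\e(-vw/\tau)P_vB(w)=c(w-\tau)-c(w).
\]
Integrate along a vertical line that avoids the diagonal points. By the residue
theorem, the new element $\tilde\omega$ has value
\[
-\ii\,\tau^{-1/2}\sum_{w\bmod\tau}\e(-vw/\tau)\,P_v\tilde\omega(w)
\]
at $v$. This finite Fourier transform intertwines the representations
$\widetilde U$, so it is a multiple of a unitary map. Unit eigenvectors of $U(e)$ and
$U(e^*)$ have inner products of absolute value $n^{-1/2}$. Hence the entries of this
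$k\times k$ matrix have absolute value $(\tau n)^{-1/2}=k^{-1/2}$, and it is unitary.
\end{proof}

\subsection{State integrals}

Assume~\eqref{adm}. Extend $\mu$ to $\Lambda$ so that $|\e(k\mu(a))|=|\s^a|$, and put
$\xi=\alpha+\tau\mu$. Then $U(a)=\e(-\xi(a))X^a$ is unitary. With
$\bar X^a=\e(-\xi(a))Y^a$, we have $\Theta^a=X^a\otimes\bar X^a$. In the standard
model, define
\[
\eta=\bigotimes_j\eta_j,\qquad\eta_j(w)=G_\tau(w+\xi'_j)\,\e(-\xi''_jw/\tau).
\]
By~\eqref{Gfe}, $(\bar x_j^{-1}+\bar y_j^{-1})\eta_j=\eta_j$. Let $K(b)$ be the value
of $\bar X^b\eta$ at $w=0$ in the model attached to the basis $l_i,l_i^*$.

\begin{lemma}\label{lem.K}
For every $R$, we have $\eta\in\calH_R$ when $\tau$ is small. Up to a phase that is
independent of $b$,
\[
K(b)\sim e^{-\sv/\tau}\big(C\,p^{-b}+K_1(b)\tau+K_2(b)\tau^2+\cdots\big),\qquad C\ne0.
\]
\end{lemma}

\begin{proof}
Put $w=\ii\rho$ and $z_j=\e(\alpha'_j+\ii\rho_j)$. By~\eqref{Gasy},
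$\bar X^b\eta=e^{\mathcal V(\rho)/\tau}A(\rho,\tau)$, where
\[
\mathcal V(\rho)=-\frac1{2\pi\ii}\sum_j\Li_2(z_j)+2\pi\alpha''\cdot\rho,\qquad
A(\rho,0)=z^{-b}\prod_j(1-z_j)^{\mu'_j-1/2}|z_j|^{-\mu''_j}.
\]
The amplitude $A$ has an expansion in powers of $\tau$ and is $O(e^{C|\rho|})$,
uniformly for bounded real $b$. The Hessian of $\Re\mathcal V$ is diagonal, with
entries $-2\pi\Im\frac{z_j}{1-z_j}<0$. The gradient of $\Re\mathcal V$ vanishes at
$z=p$, where $\Re\mathcal V=-\sv$. Hence $\Re\mathcal V\le C-c|\rho|$, which gives the
first claim.

Let $E=\{l'':l\in L\otimes\BR\}$, with the quadratic form $Q(l'')=l'\cdot l''$. Up to
a phase and a constant independent of $\tau$,
\[
K(b)=\tau^{-\dim E/2}\int_Ee^{(\mathcal V(\rho)-\pi\ii Q(\rho))/\tau}A(\rho,\tau)\,d\rho .
\]
The point $z=p$ lies in $E$, because $E^\perp=\{l':(l',0)\in L\otimes\BR\}$ and
$|p^l|=1$ on $L$. The derivative of $\mathcal V-\pi\ii Q$ in the direction $l''$ is
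\[
\ii\big(l'\cdot\log z+l''\cdot\log(1-z)-2\pi\ii\alpha(l)\big),
\]
and it vanishes at $z=p$. So the phase has a critical point on the contour, at which
its real part has a nondegenerate global maximum. Laplace's method gives the
expansion.
\end{proof}

\subsection{The Wronskian}

Let $\phi$ be a unit functional on $V$ with $\phi X^l=\e(\kappa(l))\phi$ for
$l\in L$, and put $F(a)=\phi(X^a\psi)$. Thus
$|F(a)|=|\s^a|^{1/n}J(\tau,\kappa+\tau\la a,\cdot\ra,\s)$.

\begin{theorem}\label{thm.W}
There are finitely many Laurent polynomials $P_{ab}$, depending only on $L$, with
$\sum P_{ab}(1)p^{a-b}=\mathsf j$, such that for all small $\tau$
\begin{equation}\label{W}
\Big|\sum_{a,b}P_{ab}(\e(\tau/2))\,F(a)\,K(b)\Big|=\Xi\,\widetilde J,
\end{equation}
where
\[
\log\Xi=\frac{\Vol(\s)}{2\pi nk}
+\frac1k\sum_j\Big(\Re\xi'_j-\frac{1-\tau}2\Big)\log|1-\s_j| .
\]
\end{theorem}

\begin{proof}
Subtracting the three-term relations for $\psi_j$ and $\eta_j$ gives
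\[
(\Theta^{e_j}-1)(\psi_j\otimes\bar x_j^{-1}\eta_j)
+(\Theta^{e_j^*}-1)(\psi_j\otimes\bar y_j^{-1}\eta_j)=0 .
\]
So there is a 1-cocycle $\omega_j$ with
$\omega_j(e_j)=\psi_j\otimes\bar y_j^{-1}\eta_j$ and
$\omega_j(e_j^*)=-\psi_j\otimes\bar x_j^{-1}\eta_j$, which vanishes on the other
standard basis vectors. Let $\omega$ be the cup product of the $\omega_j$, and expand
\[
\omega[l_1,\dots,l_N]=\sum_{a,b}P_{ab}(\e(\tau/2))\,X^a\psi\otimes\bar X^b\eta .
\]
The substitution $\tau=0$, $X^a=p^a$, $\bar X^b=p^{-b}$ sends $\Theta^a$ to $1$ and
$\omega_j(a)$ to $a'_j(1-p_j)-a''_jp_j$. This gives
$\sum P_{ab}(1)p^{a-b}=\mathsf j$.

The left side of~\eqref{W} is $\|\tilde\omega(0)\|$, computed in the basis
$l_i,l_i^*$. This is the norm of the projection of $\tilde\omega$ to the line fixed by
$\widetilde U(L)$. By Lemma~\ref{lem.cocycle}, we may compute it in the standard basis.
There $\tilde\omega=\bigotimes\tilde\omega_j$, with
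\[
\tilde\omega_j(w)=\psi_{j,w}\,G_\tau(w+\xi'_j+\tau)\,\e(-\xi''_jw/\tau),
\]
where $\psi_{j,w}$ is the component of $\psi_j$ in the $\e(w)$-eigenline of $U(e_j)$.

Let $\widetilde X^a=\e(\xi(a)/\tau)\widetilde U(a)$. Then $\tilde x_j^k=\s_j$,
and~\eqref{Gfe} gives $(\tilde x_j+\tilde y_j)\tilde\omega_j=\tilde\omega_j$. Thus
$\tilde\omega$ is a multiple of the vector $\psi$ attached to $(-1/\tau,\s)$. The line
fixed by $\widetilde U(L)$ is the $\e(\kappa/\tau)$-eigenline of the $\widetilde X^l$.

This proves~\eqref{W}, with $\Xi$ equal to the product of the geometric means of the
$\|\tilde\omega_j(w)\|$. To compute these means, fix a diagonal point $w_0$ and use the
points $w_0+(i+i')/n$, with $0\le i<n$ and $0\le i'<k$. They are equidistributed both
modulo $1$ and modulo $\tau$. The factors $\psi_{j,w}$ contribute $1$. The factors
$G_\tau$ are evaluated by~\eqref{Gmult} and~\eqref{G1}, and
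$|\e(-\xi''_jw/\tau)|=|1-\s_j|^{-w/k}$. The stated value of $\Xi$ follows.
\end{proof}

Since $\log\Xi$ is an affine function of $\tau$, Lemma~\ref{lem.K} has the following
consequence.

\begin{corollary}\label{cor.lower}
For every geometric triangulation, there are a finite set $A\subset\Lambda$ and $c>0$
such that for all large $n$
\[
\max_{a\in A}J(\tau,\kappa+\tau\la a,\cdot\ra,\s)\ge c\,\widetilde J\,e^{\sv/\tau}.
\]
If $k=1$ and~\eqref{adm} holds, then $\widetilde J=1$.
\end{corollary}

\section{A recursion in the order of the root of unity}\label{sec.level}

We call $t=1/\tau$ the \emph{level}, and compare the levels $t\ge1$ and $t+1$. Objects
at level $t+1$ carry a subscript $+$. Put $\beta=1+\tau$.

\subsection{The vector $\psi$}

Fix $s\in\Hom(\Lambda,\BC)$ with $\e(ks(a))=\s^a$, and let $X^a=\e(\tau s(a))W(a)$ at
every level. By~\eqref{Gfe}, the vector
\[
\Psi_t(j)=\prod_i\Phi_\tau\big(\tau(s'_i+j_i)\big)\,\e(\tau s''_ij_i)
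\]
is a multiple of $\psi$. The absolute value of the multiple is bounded above and below.
To see this, take $N=1$. By~\eqref{Gmult}, the product of the $nk$ numbers
$\Phi_\tau(\tau s'+(i+i')/n)$ does not depend on $n$. By~\eqref{Gfe}, they agree up to
bounded factors with the entries of $\Psi_t$, each entry occurring $k$ times.

For a Schwartz function $f$ on $\BR^N$, define $M_f\colon V\to V_+$ by
\[
(M_fg)(j_+)=\sum_{j\in\BZ^N}f(\beta j-j_+)\,g(j).
\]

\begin{lemma}\label{lem.level}
Let $f(v)=e^{-\pi v\cdot v+\lambda\cdot v}$ with $\lambda\in\BC^N$, and
$f_t(v)=f(v+\tau s')\,\e(-s''\cdot v/(t+1))$. Then
\begin{equation}\label{level}
M_{f_t}\Psi_t=\sum_{a\in\Lambda}g_a(\beta)\,X_+^a\Psi_{t+1},
\end{equation}
where the $g_a$ are continuous on $[1,2]$ and $|g_a|\le Ce^{-c|a|^2}$. For
$z=\e(u)\in(\BC\setminus\{0,1\})^N$,
\begin{equation}\label{gz}
g_f(z):=\sum_ag_a(1)z^a=\prod_i\Phi_1(u_i)\sum_{j\in\BZ^N}f(u+j)\prod_i(1-z_i)^{-j_i}.
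\end{equation}
\end{lemma}

\begin{proof}
We may take $N=1$. For $v=\beta j-j_++\tau s'$, the product formula~\eqref{Gprod} and
continuity in $\tau$ give
\[
\Phi_\tau\Big(\frac{s'+j}t\Big)=\Phi_{\tau_+}\Big(\frac{s'+j_+}{t+1}\Big)\,\Phi_\beta(v).
\]
Hence $M_{f_t}\Psi_t=g(x_+)\Psi_{t+1}$, where
\[
g(x)=\sum_{j\in\BZ}(f\Phi_\beta)(v+j\beta),\qquad x=\e(v/\beta).
\]
Put $\z_+=\e(-1/\beta)$. Then $y_+^{-b}\Psi_{t+1}=(\z_+x_+;\z_+)_b^{-1}\Psi_{t+1}$. So it
suffices to expand $g$ in the functions $x^a$ and $(\z_+x;\z_+)_b^{-1}$, with continuous
coefficients of Gaussian decay. At $\beta=1$ such an expansion gives~\eqref{gz}.

Let $\frac12<\Im v<1$ and $X=\e(y/\beta)$. By the residue theorem,
\[
g(x)=\frac1\beta\int(f\Phi_\beta)(y)\,\frac{X}{X-x}\,dy .
\]
The contour consists of the lines $\Im y=\pm1$ and a loop at distance $\frac12$ around
the ray $[1,\infty)$, which contains the poles of $\Phi_\beta$. By~\eqref{Gfe}, on the
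loop and for $|\Im y|\ge\frac12$ we have
$\log|\Phi_\beta(y)|\le C(1+|\Re y|)(1+|\Im y|)$.

On the two lines, expand the kernel in a geometric series. The coefficient of $x^a$ is
an integral of $f\Phi_\beta X^{-a}$. Moving the line outwards to height $h\ge1$ bounds
it by $Ce^{Ch^2-2\pi|a|h/\beta}$. We take $h=\max(1,\epsilon|a|)$ with $\epsilon$ small.

On the loop, use Newton's expansion with the nodes $X_j=\z_+^{-j}$:
\[
\frac1{X-x}=-\sum_{b=0}^{B-1}\frac{\prod_{j=1}^b(X-X_j)}{\prod_{j=1}^{b+1}(x-X_j)}
+\frac1{X-x}\prod_{j=1}^B\frac{X-X_j}{x-X_j}\,.
\]
By~\eqref{Gfe}, $(\z_+X;\z_+)_b\,\Phi_\beta(y)=\Phi_\beta(y-b)$. So in the $b$-th term
the loop can be translated by $b$, and the integral is $O(e^{-cb^2})$. The remainder
tends to zero for the same reason. For rational $\beta$ there are finitely many nodes,
and the expansion extends analytically to every $x\ne0$ that is not a node. The
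eigenvalues of $x_+$ are not nodes, since $\s\ne1$.
\end{proof}

\subsection{Change of basis}

Let $\varsigma(a)=(-1)^{a'\cdot a''}$. It is a character on every isotropic sublattice.
For $a\in\BR^{2N}$ put $\pi(a)f(v)=\e(a'\cdot(v+a''/2)/\beta)f(v+a'')$. The definition
of $M_f$ gives
\begin{equation}\label{cov}
W_+(a)M_f=\varsigma(a)M_{\pi(a)f},\qquad M_fW(a)=\varsigma(a)M_{\pi(\beta a)f}
\qquad(a\in\Lambda).
\end{equation}
Let $f\mapsto\hat f$ be the unitary change of model, continuous in $\beta$, in which
$\pi(l_i)$ is multiplication by $\e(v_i/\beta)$ and $\pi(d)$ is translation by $d$. It
takes Gaussians to Gaussians. Write $\varsigma(l_i)=\e(\nu_i)$ with
$\nu_i\in\{0,\frac12\}$, and put $o_i=\alpha(l_i)+\nu_i$. Note that $ro\in\BZ^N$.

Call a coset $\calC\subset\BR^N$ of $\BZ^N$ \emph{spectral at level $t$} if there are
unit functionals $\phi_m$, $m\in\calC$, with
$\phi_mW(l_i)=\e(\alpha(l_i)-m_i/t)\phi_m$. We normalize them by
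$\phi_{m+d}=\phi_mW(d)$.

\begin{lemma}\label{lem.basis}
If $\calC+o$ is spectral at level $t+1$, then $\calC$ is spectral at level $t$, and
\begin{equation}\label{basis}
\phi_{+,m+o}\,M_f=c\sum_{d\in\BZ^N}\varsigma(d)\,\hat f(o-m/t-\beta d)\,\phi_{m+d},
\end{equation}
where $|c|=1$ and $c$ is independent of $m$ and $f$.
\end{lemma}

\begin{proof}
Consider the $V^*$-valued distribution $\hat f\mapsto\phi_{+,m+o}M_f$. By the first
equation in~\eqref{cov} for $a=l_i$, it is a sum of delta functions on
$o-m/t+\beta\BZ^N$. By the second equation for $a=l_i$, the coefficient at $o-m/t$ has
the eigenvalues required of $\phi_m$. The two equations for $a=d$ then
give~\eqref{basis}, with a constant $c$ independent of $m$. In particular this
coefficient is nonzero.

Now average the squared Hilbert--Schmidt norm of $M_{\pi(a)f}$ over $a$ in a large box
of $\BR^{2N}$. The cross terms disappear. The limit is $n^N\|f\|^2$ by the definition of
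$M_f$, and $|c|^2n^N\|\hat f\|^2$ by~\eqref{basis}. Hence $|c|=1$.
\end{proof}

\subsection{The classical limit}

The next lemma shows that the characteristic roots of the recursion are governed by the
volume.

\begin{lemma}\label{lem.symbol}
Let $\beta=1$. Suppose that $z^{l_i}=\e(\alpha(l_i)-\mathbf m_i)$ with
$\mathbf m\in\BR^N$, and put $c_i=z^{l_i^*}$. Then
\[
Z_f(z):=\sum_d\varsigma(d)\hat f(o-\mathbf m-d)\,c^d=\varrho(z)\,g_f(z),\qquad
|\varrho(z)|=|c|^{o-\mathbf m}\,e^{\Vol(z)/2\pi},
\]
where $\varrho(z)$ does not depend on $f$. Moreover, $g_f(z)\ne0$ for some $\lambda$.
\end{lemma}

\begin{proof}
The distributions $\theta$ with $\theta\circ\varsigma(a)\pi(a)=(z^a/|z^a|)\theta$ for
$a\in\Lambda$ form a line. In each of our two models, this line contains a Dirac comb on
a coset of $\BZ^N$ with coefficients of absolute value $1$. For either comb, the average
of $|\theta(\pi(a)f)|^2$ is $\|f\|^2$. So the two combs agree up to a phase.

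Choose a real $b$ such that $\pi(\ii b)\pi(a)\pi(-\ii b)=|z^a|\pi(a)$, and apply both
combs to $\pi(\ii b)f$. Up to a phase, $\pi(\ii b)$ is
$f(v)\mapsto|1-z|^{-v}f(v+\ii\Im u)$ in the first model. In the second it is
multiplication by $|c|^{-v}$, because $|z^l|=1$ on $L$. Hence, up to a phase independent
of $f$,
\[
|1-z|^{-\Re u}\sum_jf(u+j)(1-z)^{-j}=|c|^{\mathbf m-o}Z_f(z).
\]
By~\eqref{G1}, $|\Phi_1(u_i)|=e^{-D(z_i)/2\pi}|1-z_i|^{-\Re u_i}$. Comparison
with~\eqref{gz} gives the first claim. The sum in~\eqref{gz} is a nonzero theta function
of $\lambda$, which gives the second.
\end{proof}

\section{Asymptotics}\label{sec.asy}

\subsection{A maximum principle}

Let $t$ run through a progression of step $1$, and let $\calC_t$ be spectral cosets with
$\calC_{t+1}=\calC_t+o$. Put $F_t(m)=\phi_m\Psi_t$. Let $S^d$ be the shift by $d$, let
$\Delta_i=S^{l_i^*}-p^{l_i^*}$, and write $\Delta^I=\prod\Delta_i^{I_i}$ for a
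multi-index $I$.

\begin{proposition}\label{prop.max}
If $\calT$ is rigid, there is $\delta>0$ such that one of the following holds, for all
bounded $m\in\calC_t$ as $t\to\infty$.
\begin{enumerate}
\item[(a)] $F_t(m)=O(e^{(\sv-\delta)t})$.
\item[(b)] $F_t(m)\ne0$, and $\Delta^IF_t(m)=o(t^{-|I|/4})F_t(m)$ for every $I\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of constants.}
Let $\mathcal U$ be a small neighborhood of $p$ that contains no other solution of
$z^l=p^l$. By rigidity, there are $\epsilon>0$ and $0<\delta<\sv$ such that
\begin{equation}\label{gap}
\frac{\Vol(z)}{2\pi}\le\sv-2\delta\quad\text{if }z\notin\mathcal U,\quad
z^{l_i}=\e(\alpha(l_i)-\mathbf m_i),\quad\|\mathbf m\|\le\epsilon .
\end{equation}
The ratios $|\psi_i(j-1)/\psi_i(j)|$ are bounded above and $\psi_i$ is periodic, so
$|F_t|\le e^{Ct}$. Choose $R>2C/\epsilon$ so large that
$\|(\log|z^{l_i^*}|)_i\|<R$ on $\mathcal U$.

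\emph{Step 2: an extremal point.}
Suppose that (a) fails, and fix $A\ge1$. Given a level $t_1$, let $(t,m,I_0)$ maximize
\[
t^{|I|/4}\,|\Delta^IF_t(m)|\,e^{-R\|m\|-(\sv-\delta)t}
\qquad(t\le t_1,\ m\in\calC_t,\ |I|\le A).
\]
The maximum tends to infinity with $t_1$. Hence $t\to\infty$, and eventually
$\|m\|\le\epsilon t$. Let $\mathcal N=t^{|I_0|/4}|\Delta^{I_0}F_t(m)|$.

Any sequence of levels $t_1\to\infty$ has a subsequence along which $m/t\to\mathbf m$,
$t_1-t\to j_0\le\infty$, and one of two cases occurs:
\begin{enumerate}
\item[(i)] $m$ is constant; we put $\varpi(d)=e^{R\|d\|}$;
\item[(ii)] $\|m\|\to\infty$ and $m/\|m\|\to\theta$; we put
$\varpi(d)=e^{R\theta\cdot d}$.
\end{enumerate}
By maximality, after passing to a further subsequence the limits
\[
h_{j,I}(d)=\lim\mathcal N^{-1}t^{|I|/4}\Delta^IF_{t+j}(m+jo+d)\qquad(j\le j_0)
\]
exist. They satisfy $|h_{0,I_0}(0)|=1$ and
\begin{equation}\label{hbound}
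|h_{j,I}(d)|\le e^{(\sv-\delta)j}\,\varpi(jo+d).
\end{equation}

\emph{Step 3: the limiting equations.}
The relations $(x_j+y_j-1)\Psi_t=0$ give difference equations $\calL_{j,t}F_t=0$.
Equations~\eqref{level} and~\eqref{basis} give a difference equation relating $F_t$ and
$F_{t+1}$. In all of these, the coefficient of $S^d$ is a smooth function of $m/t$, and
it is $O(e^{-c|d|^2})$ together with each of its derivatives. By the discrete Leibniz
rule, $\Delta^IF_t$ satisfies the same equations up to terms
$t^{-|I-I'|}\Delta^{I'}F_t$ with $I'<I$. These terms vanish in our limit. Before taking
the limit, our sequences are uniformly $O(e^{R\|d\|})$, so dominated convergence applies.

Let $\calB$ be the Banach algebra $\ell^1(\BZ^N,\varpi)$, and $\calI$ the closed ideal
generated by the limits $\calL_j$ of the $\calL_{j,t}$. Then $h_{j,I}$ is a bounded
functional on $\calB/\calI$. For each $f$ we have $g_fh_{j+1,I}=Z_fh_{j,I}$, up to a
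phase independent of $f$, which we suppress.

The characters of $\calB/\calI$ are the shapes $z$ with
$z^{l_i}=\e(\alpha(l_i)-\mathbf m_i)$ for which $c=(z^{l_i^*})$ satisfies
$\|\log|c|\|\le R$ in case (i), and $\log|c|=R\theta$ in case (ii). By
Lemma~\ref{lem.symbol} and compactness, finitely many $g_f$ have no common zero among
the characters. So $\sum b_fg_f=1$ for some $b_f\in\calB/\calI$. The element
$\varrho=\sum b_fZ_f$ has the value $\varrho(z)$ at each character $z$, and
$h_{j+1,I}=\varrho h_{j,I}$. Put $\varrho_r=S^{-ro}\varrho^r$. Then
\begin{equation}\label{iter}
h_{0,I}=\varrho_r^{\,i}\,S^{iro}h_{-ir,I},\qquad
\|S^{iro}h_{-ir,I}\|\le e^{-(\sv-\delta)ir}\qquad(i\ge0).
\end{equation}
Moreover, $|\varrho_r(z)|=|c|^{-r\mathbf m}e^{r\Vol(z)/2\pi}\le e^{r\Vol(z)/2\pi}$, since
$\mathbf m=0$ in case (i) and $\mathbf m=\|\mathbf m\|\theta$ in case (ii).

\emph{Step 4: only $p$ survives.}
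In case (ii) no character lies in $\mathcal U$. By~\eqref{gap}, the spectral radius of
$\varrho_r$ is at most $e^{(\sv-2\delta)r}$. Then~\eqref{iter} forces $h_{0,I_0}=0$,
which is false. So we are in case (i).

By~\eqref{jac}, there are Laurent polynomials $E$ and $A_{ij}$ in the shifts such that
\begin{equation}\label{idem}
E(p)=1,\qquad E\Delta_i=\sum_jA_{ij}\calL_j .
\end{equation}
The functional $(1-E)h_{j,I}$ factors through $\calB/(\calI,E)$. The characters of this
algebra lie outside $\mathcal U$, so the same argument gives $(1-E)h_{0,I}=0$.
By~\eqref{idem}, $h_{0,I}(d)$ is then a multiple of $p^d$.

If $j_0=\infty$, then $|h_{r,I_0}(-ro)|=|\varrho_r(p)|=e^{r\sv}$, which
contradicts~\eqref{hbound}. Hence $j_0$ is finite, and $h_{j_0,I}(d)=\lambda_Ip^d$ with
$\lambda_{I_0}\ne0$.

Finally, if $\Delta^I=\Delta_i\Delta^{I'}$, then~\eqref{idem} gives
\begin{equation}\label{nak}
E\Delta^IF_t=\sum_jA_{ij}\Delta^{I'}(\calL_j-\calL_{j,t})F_t .
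\end{equation}
At bounded arguments, the coefficients of $\calL_j-\calL_{j,t}$ are $O(1/t)$, and their
$i$-th differences are $O(t^{-i})$. So at level $t_1$ the right side is
$O(t^{-1/2-|I|/4}\mathcal N)$. Thus $\lambda_I=0$ for $I\ne0$, and therefore
$\lambda_0\ne0$. Since $A$ and the sequence of levels were arbitrary, (b) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.QM}}

We may assume~\eqref{adm}, since otherwise $J=\widetilde J=0$. Throughout our residue
class, $\phi=\phi_m$ with $m_i=s(l_i)-\mu(l_i)$. By Lemma~\ref{lem.basis} and
$ro\in\BZ^N$, the coset of $m$ belongs to a family $\calC_t$ as above.

In case (a) of Proposition~\ref{prop.max}, we have $J=O(e^{(\sv-\delta)/\tau})$, and
Corollary~\ref{cor.lower} shows that $\widetilde J=0$.

Consider case (b). Up to a constant, $F(d)=\e(\tau s(d))F_t(m+d)$. So the numbers
$\mathsf y_I=\Delta^IF(0)/F(0)$ are $O(\tau^{|I|/4})$, and so are their shifts. The
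function $F$ satisfies three-term equations whose coefficients are analytic in $\tau$,
depend only on $L$, $\alpha$ and $\mu$, and reduce to those of $\calL_j$ at $\tau=0$. So
it satisfies the analogue of~\eqref{nak}. Evaluate this at $0$ for $0<|I|<A$, and expand
each Laurent polynomial in the $\Delta_i$ to order $A$. We obtain a linear system
\[
(\mathsf U+\tau\mathsf B(\tau))\,\mathsf y=\tau\mathsf b(\tau)+O(\tau^{A/4}),
\]
where $\mathsf U$ is unipotent and $\mathsf B,\mathsf b$ are analytic. As $A$ is
arbitrary, each ratio $F(a)/F(0)$ has an asymptotic expansion in powers of $\tau$, with
constant term $p^a$. Now Theorem~\ref{thm.W} and Lemma~\ref{lem.K} give
\[
J\,e^{-\sv/\tau}\,\big|C\,\mathsf j+c_1\tau+c_2\tau^2+\cdots\big|\sim\Xi\,\widetilde J .
\]
Since $J\ne0$ and $C\mathsf j\ne0$, we conclude that $\widetilde J\ne0$ and that $J$ has
the stated expansion. \qed

\subsection{The series $\Omega$}

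Suppose that $\mu$ is real on $L$. Fix a real extension $\mu_0$ of $\mu$, and choose
$\xi$ with real part $\xi_0=\alpha+\tau\mu_0$. Let $\eta_0$ and $K_0$ be defined using
$\xi_0$ in place of $\xi$. Since $\xi-\xi_0$ is imaginary and vanishes on $L$, we have
$\eta=\prod_j|\s_j|^{\xi''_{0,j}/k}\,Y^b\eta_0$ up to a phase, with
$b\in\ii L\otimes\BR$. The operator $Y^b$ does not change the value at $0$ in the model
attached to $L$. So $K$ and $K_0$ differ by the same factor, and
\begin{equation}\label{Omega}
\Omega(\tau)=e^{\Vol(\s)/2\pi nk}
\prod_j|\s_j|^{-\xi''_{0,j}/k}\,|1-\s_j|^{(\xi'_{0,j}-\frac{1-\tau}2)/k}\cdot\Omega_0(\tau),
\end{equation}
where $\Omega_0$ depends on neither $k$ nor $\s$. The Gaussian integral in
Lemma~\ref{lem.K} gives
\[
\Omega_0(0)=|\mathsf j|^{-1/2}\prod_j|p_j|^{\mu''_{0,j}}|1-p_j|^{-\mu'_{0,j}}.
\]

\section{The BWY invariants}

\subsection{Layered triangulations}

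Let $\lambda_0,\dots,\lambda_N=\vphi(\lambda_0)$ be ideal triangulations of the surface,
without self-folded triangles, each obtained from the previous one by a flip. Assume that
every edge is eventually flipped when the sequence is continued periodically. The
\emph{layered triangulation} of $M_\vphi$ has one tetrahedron for each flip. As slopes we
take the loops around the punctures.

Let $\Gamma$ be the free abelian group on the edges of $\lambda_0$. Let $(\cdot,\cdot)$
be its Chekhov--Fock form, with radical $\Gamma_0$. By~\cite[Prop.~5]{BL}, the sums of the
edges at the punctures span $\Gamma_0\otimes\BQ$, and the elementary divisors of the form
on $\Gamma/\Gamma_0$ are $1$ or $2$. Hence the dual lattice $\widehat\Gamma$ of
$\Gamma/\Gamma_0$ satisfies $2\widehat\Gamma\subset\Gamma/\Gamma_0$.

We identify the edges of each $\lambda_j$ with a basis of $\Gamma$. If $\gamma_j$ is the
edge removed by the $j$-th flip, then the new edge is $-\gamma_j$, and any other edge $b$
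becomes $b+\max((\gamma_j,b),0)\gamma_j$. The map $\vphi$ induces an automorphism $g$ of
$\Gamma$. Since every edge is eventually flipped, the $g^i\gamma_j$ generate $\Gamma$.

Orient $M_\vphi$ so that the shape $z_j$ of the $j$-th tetrahedron is minus the shear
coordinate of $\gamma_j$. The sides $b$ of the flipped quadrilateral carry $1/(1-z_j)$ or
$1-1/z_j$, according as they contribute $-1$ or $+1$ to $(\gamma_j,b)$. The following is
the additive form of the standard correspondence between gluing equations and periodic
shear coordinates~\cite{BWY1,GY2}.

\begin{lemma}\label{lem.shear}
A real linear form $\xi$ on $\Lambda$ vanishes on $L$ if and only if there are linear
forms $w_0,\dots,w_N$ on $\Gamma/\Gamma_0$ with
\begin{equation}\label{shear}
w_j=w_{j-1}-\xi''_j\,(\gamma_j,\cdot),\qquad w_j(\gamma_j)=\xi'_j,\qquad w_N\circ g=w_0 .
\end{equation}
The $w_j$ are integral if $\xi$ is.
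\end{lemma}

\begin{proof}
Label the three pairs of edges of the $j$-th tetrahedron by $\xi'_j$, $-\xi''_j$ and
$\xi''_j-\xi'_j$. Let $-w_j(b)$ be the sum of the labels at an edge $b$ of $\lambda_j$,
taken over the tetrahedra below $\lambda_j$. The first equation of~\eqref{shear} records
how these sums change under a flip. The second is the equation of the edge $\gamma_j$. The
sum of $w_j$ over the edges at a puncture is, up to sign, the holonomy of the slope.
\end{proof}

We use the lemma in two ways. First, taking $\xi=\la\cdot,l\ra$ shows that each $l\in L$
comes from elements $b_j\in\widehat\Gamma$ with
\begin{equation}\label{bj}
b_{j-1}=b_j+l'_j\gamma_j,\qquad l''_j=(\gamma_j,b_j),\qquad b_N=gb_0 .
\end{equation}
Second, suppose the triangulation is geometric. The geometric angles and the taut angles
$(\pi,0,0)$ both have angle sums $2\pi$ and no rotation along the slopes. Therefore
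\begin{equation}\label{taut}
\alpha(l)=\tfrac12\textstyle\sum_jl'_j\qquad(l\in L).
\end{equation}
So we may take $r=2$. By the lemma, the shear coordinates of the complete structure have
logarithms that vanish on $\Gamma_0$.

\subsection{The trace as a state sum}

Let $n$ be odd, $q=\e(1/n)$ and $\tau=2/n$. By~\cite[Thm.~16]{BWY1}, the invariant can be
computed in the Chekhov--Fock algebra, which has basis $Z^b$, $b\in\Gamma$, with
$Z^bZ^c=q^{(b,c)}Z^{b+c}$. With our identifications, the coordinate change~\cite{BL} of
the $j$-th flip is
\[
Z^b\mapsto(-q^{-1}Z^{\gamma_j};q^{-2})_{(\gamma_j,b)}^{-1}\,Z^b .
\]

Let $\s$ be joined to $p$ or to $\bar p$ by a path of solutions of the edge equations.
Write the shear monomial of $c\in\Gamma_0$ as $\e(2\vartheta(c))$, where $\vartheta$ is
continued along the path from $0$. Let $\rho_0$ be the irreducible representation in which
each $Z^{nb}$ acts by the shear monomial of $b$, and $Z^c$ acts by $\e(\tau\vartheta(c))$
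for $c\in\Gamma_0$. Then $T_\vphi(q)=\tr H$, where $H$ intertwines $\rho_0$ with its image
under $\vphi$ and $|\det H|=1$. Theorem~\ref{thm.1} concerns the constant path.

\begin{proposition}\label{prop.trace}
We have $|T_\vphi(q)|=J(\tau,\alpha+\tau\mu,\s)$, where $\mu$ does not depend on $n$. For
the constant path, $\mu(l)=-\frac12\sum_jl'_j$.
\end{proposition}

\begin{proof}
Realize $\rho_0$ so that the monomials are multiples of unitary operators. Choose
$\theta_j$ with $\theta_j^n=1-\s_j$, and put
$\rho_j(Z^b)=\theta_j^{-(\gamma_j,b)}\rho_{j-1}(Z^b)$. By periodicity of the shear
coordinates, $\rho_N\circ g$ and $\rho_0$ have the same central character. So there is a
unitary operator $\mathsf G$ with $\rho_N(Z^{gb})\mathsf G=\mathsf G\rho_0(Z^b)$.

Regard the $j$-th factor of $V$ as the space of functions $u$ on the $n$-th roots of
$\s_j$, with $y_ju(x)=\theta_ju(q^{-2}x)$. Write $[u]_j=u(-q^{-1}\rho_j(Z^{\gamma_j}))$.
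The commutation relations give
\begin{equation}\label{slide}
\rho_{j-1}(Z^{b+a\gamma_j})\,[u]_j=(-q)^a\,[X^{(a,(\gamma_j,b))}u]_j\,\rho_j(Z^b).
\end{equation}
For $a=0$ and $u=\psi_j$, this says that $[\psi_j]_j$ implements the $j$-th flip. The
eigenvalues of $\rho_j(Z^{\gamma_j})$ have equal multiplicities, so
$|\det[\psi_j]_j|=1$. Hence $H=[\psi_1]_1\cdots[\psi_N]_N\mathsf G$ and
$\tr H=\phi(\psi)$, where
\[
\phi(u_1\otimes\dots\otimes u_N)=\tr\big([u_1]_1\cdots[u_N]_N\mathsf G\big).
\]

We claim that $\|\phi\|=1$. Let $\widehat Z^b$ be the unitary part of $\rho_0(Z^b)$. Then
$\|\phi\|^2$ is the average of $|\tr(\widehat Z^b\mathsf G)|^2$ over $b=\sum a_j\gamma_j$
with $a\in(\BZ/n\BZ)^N$. This function of $b$ is invariant under $(g-1)\Gamma$, and the
$\gamma_j$ generate $\Gamma/(g-1)\Gamma$. So we may average over all
$b\in\Gamma/(\Gamma_0+n\Gamma)$ instead. The corresponding $\widehat Z^b$ form an
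orthogonal basis of the matrix algebra, and $\mathsf G$ is unitary. The average is
therefore $1$.

Now let $l\in L$. The elements $2b_j$ of~\eqref{bj} lift to $\Gamma$, with the last
equation holding up to some $c\in\Gamma_0$. Move $Z^{2b_0}$ once around the trace,
using~\eqref{slide}. This gives $\phi X^{2l}=\e(2\tau\mu(l))\phi$, where
$\mu(l)=-\frac12\sum l'_j+\frac12\vartheta(c)$ for the appropriate sign of $c$. Also
$X^{nl}=\s^l$. As $n$ is odd, it follows that $\phi X^l=\pm\e(\tau\mu(l))\phi$, with a
sign that is constant along the path. At the start of the path, taking $n$-th powers shows
that the sign is $p^l=\e(\alpha(l))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
Apply Theorem~\ref{thm.QM} with $k=r=2$, and let $\widetilde T_i=\widetilde J$ for
$n\equiv i\bmod4$. By~\eqref{taut}, the linear forms
$\xi_0-(\frac{1-\tau}2,0)$ and $\log|\s|$ both vanish on the Lagrangian $L$. So their
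symplectic pairing is zero, and the product in~\eqref{Omega} equals $1$. Finally,
$\Vol(\s)=\pm\Vol(M_\vphi)$. This gives~\eqref{main}, with the series $\Omega_0$.
\end{proof}

\begin{example}
For $\vphi=LR$, the lattice $L$ is spanned by $2e_j^*-e_j$ for $j=1,2$, and
$p_j=\e(1/6)$. Thus $\Omega_0(0)=1/\sqrt3$. For $\s=\bar p$, the eigenline that defines
$\widetilde J$ is the one on which $\tilde x_j=\ii^n\e(1/6)$. Hence
\[
\widetilde J=|1-\ii^n\e(1/6)|^{-1}=\tfrac1{\sqrt2}\big(\sqrt3-(-1)^{(n-1)/2}\big).
\]
These are the constants observed numerically in~\cite[Sec.~5.3]{GY1}.
\end{example}

\subsection{Fourth roots of unity}

For the once-punctured torus, Garoufalidis--Yu~\cite[Sec.~4]{GY1} interpret the leading
coefficient as a trace for the balanced algebra. We adapt their idea to prove
nonvanishing.

\begin{lemma}\label{lem.power}
Suppose that the layered triangulation is geometric. There is $m_0$ such that
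$\widetilde T_1\widetilde T_3\ne0$ for $\vphi^m$ whenever $m$ is a positive multiple of
$m_0$.
\end{lemma}

\begin{proof}
Consider the quantum torus of $\widehat\Gamma$ with
$Z^bZ^c=\e(-n(b,c)/4)Z^{b+c}$. Its center is spanned by the $Z^{2b}$,
$b\in\Gamma/\Gamma_0$. Let $\rho_0$ be the irreducible representation in which $Z^{2b}$
acts by the shear monomial of $b$.

Repeat the construction of Proposition~\ref{prop.trace} with $q$ replaced by
$\tilde q=\e(-n/4)$ and with $\theta_j^2=1-\s_j$. It gives an invertible matrix
$\widetilde H$ and a functional $\phi$ with $\tr\widetilde H=\phi(\psi)$, where $\psi$ is
now attached to $-1/\tau$. This time~\eqref{bj} applies without doubling. So
$\phi X^l=(-\tilde q)^{-\sum l'_j}\phi$ for all $l\in L$, and this eigenvalue is
$\e(\kappa(l)/\tau)$ by~\eqref{taut}. Hence $\tr\widetilde H\ne0$ implies
$\widetilde J\ne0$.

For $\vphi^m$, the same construction gives $\widetilde H^m$ up to a scalar. Let $B$ be the
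tensor product of the matrices $\widetilde H$ for $n=1$ and $n=3$. Pass to a power of $B$
such that no ratio of distinct eigenvalues is a root of unity. By the
Skolem--Mahler--Lech theorem, only finitely many of its powers have trace zero. The lemma
follows.
\end{proof}

\section{Rigid triangulations in every genus}

In this section we prove Theorem~\ref{thm.2}.

\subsection{The semigroup}

Given $g\ge1$, glue $2g-1$ unit squares horizontally by the permutation
$(2\,3)(4\,5)\cdots$ and vertically by $(1\,2)(3\,4)\cdots$. The commutator is a single
cycle, so the surface has one vertex and genus $g$. The first square is glued to itself
horizontally. Replacing it by a stack of such squares gives any positive number of
vertices. Let $\Sigma$ be the complement of the vertices.

Put $u_0=(-1,1)$, $u_1=(1,0)$ and $u_{i+2}=u_i+u_{i+1}$. The segments that join vertices
and are translates of $u_i$, $u_{i+1}$ or $u_{i+2}$ triangulate $\Sigma$. Flipping all
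edges of direction $u_i$ gives the next such triangulation. A power of the linear map
$u_i\mapsto u_{i+2}$ lifts to a pA map $\vphi_0$ of $\Sigma$. We call its sequence of flips
a \emph{period}, and choose the power so that every edge of the initial triangulation
$\lambda_0$ is flipped in one period. In the layered triangulation of $\vphi_0$ all edges
have degree $6$. So it is geometric, with regular tetrahedra, and the triangulations of all
powers of $\vphi_0$ are rigid by Lemma~\ref{lem.rigid}.

Flipping only the diagonal of the first square takes $\lambda_0$ to
$\mathsf t(\lambda_0)$, where $\mathsf t$ is the Dehn twist along the horizontal core of
that square. The twist $\mathsf t$ moves the attracting foliation of $\vphi_0$ off both
invariant foliations. By ping-pong, $\vphi_0^K$ and $\mathsf t\vphi_0^K$ generate a free
semigroup for large $K$. In view of Lemma~\ref{lem.power}, Theorem~\ref{thm.2} follows from
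the next proposition.

\begin{proposition}\label{prop.examples}
If $K$ is large and all $K_i\ge K$, the layered triangulation of
$\mathsf t\vphi_0^{K_1}\cdots\mathsf t\vphi_0^{K_s}$ is geometric and rigid.
\end{proposition}

\subsection{A model angle structure}

The \emph{state} of a level surface assigns to each of its edges the sum of the dihedral
angles below it. For regular tetrahedra, the state on $\lambda_0$ is
$(5\pi/3,\pi,\pi/3)$ on the directions $(u_0,u_1,u_2)$. Call a state \emph{balanced} if its
sum at each puncture is that of the regular state. This says that there is no rotation
along the slopes. The \emph{deficit} of a set of tetrahedra is the sum of $v_3$ minus their
volumes.

Deviations from the regular state evolve by the first two equations of~\eqref{shear}, in
which the $\xi''_j$ are free parameters. The $\gamma_j$ of one period span $\Gamma$. So we
can \emph{steer}: given two balanced states near the regular one, a single period can be
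given nearly regular angles that lead from the first to the second, with angle sum $2\pi$
at every edge that is flipped. The angles depend linearly on the states.

Give the tetrahedron of $\mathsf t$ the angle $\pi/3$ at the two diagonals, $2\pi/3$ at the
vertical sides and $0$ at the horizontal sides. The two vertical sides are the same edge,
whose state changes from $\pi/3$ to $5\pi/3$. So this flip takes the regular state on
$\lambda_0$ to the regular state on $\mathsf t(\lambda_0)$, with deficit $v_3$.

Now change these angles to $(\pi/3,2\pi/3-\epsilon,\epsilon)$, and steer back to the regular
state during the next period. The volume increases by
$\epsilon\log(1/\epsilon)+O(\epsilon)$. Thus a twist and the period after it carry positive
angles that lead from the regular state to the regular state, with deficit $v_3-\delta_0$
for some $\delta_0>0$. With regular angles elsewhere, this is the \emph{model}.

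\subsection{Proof of Proposition~\ref{prop.examples}}

Let $\mathcal A$ be the compact polytope of nonnegative angle structures with no rotation
along the slopes. A \emph{configuration} is either a point of $\mathcal A$, or a limit in
$(\BC\mathbb P^1)^N$ of shapes whose edge and slope holonomies tend to $1$. Call a
tetrahedron \emph{bad} if its volume is not positive. Its deficit is then at least $v_3$.

We claim that a configuration with a bad tetrahedron has smaller volume than some point of
$\mathcal A$.

Fix a small $\epsilon>0$. Call two consecutive periods of a block $\vphi_0^{K_i}$
\emph{calm} if their total deficit is less than $\epsilon$ and neither is the first period
of the block. Their angles are then nearly regular. The state between them is nearly regular,
and it is balanced, because its rotation along each slope is small and lies in $2\pi\BZ$.
Choose $K$ so large that a block without a calm pair has deficit at least $2v_3$. If no block
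has a calm pair, then the model has larger volume, and the claim holds.

Otherwise choose one calm pair in each block that has one, and cut between its two periods.
This divides the triangulation into segments.

Consider a segment without bad tetrahedra. The angle sums at the edges flipped in it are
positive multiples of $2\pi$. Their average is $2\pi$, because both end states are balanced.
So they all equal $2\pi$, and we keep the angles of this segment.

Consider a segment that contains a bad tetrahedron and $j\ge1$ twists. It contains $j-1$
blocks without a calm pair, so its deficit is at least
$\max(1,2(j-1))\,v_3\ge jv_3$. Replace its angles by those of the model, steering in its
first and last periods to match the given end states. The new deficit is at most
$j(v_3-\delta_0)+o(1)$ as $\epsilon\to0$, with an error independent of the word. For small
$\epsilon$ this is less than $jv_3$. Making all these replacements gives a point of
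$\mathcal A$ of larger volume, which proves the claim.

By the claim, the maximum of the volume on $\mathcal A$ has only positive angles. Let $p$ be
the corresponding shapes. For $l\in L$, the direction $\la\cdot,l\ra$ is tangent to
$\mathcal A$, and the derivative of the volume in this direction is a nonzero multiple of
$\log|p^l|$; see~\cite{FG}. Hence $p$ solves the edge and slope equations, and defines the
complete hyperbolic structure. So the triangulation is geometric, and the map is pA.

The claim also shows that a limit of shapes as in Definition~\ref{def.rigid} has no bad
tetrahedron. By Lemma~\ref{lem.rigid}, the triangulation is rigid. \qed

\begin{thebibliography}{BWY2}

\bibitem[AK]{AK} J.~E. Andersen and R.~Kashaev, \emph{A TQFT from quantum Teichm\"uller
theory}, Comm. Math. Phys. \textbf{330} (2014), 887--934.

\bibitem[BBA]{BBA} S.~Baseilhac and F.~Ben Aribi, \emph{Volume Conjecture and quantum
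hyperbolic invariants: the figure eight knot complement}, arXiv:2604.16077.

\bibitem[BGP]{BGP} F.~Ben Aribi, F.~Gu\'eritaud and E.~Piguet-Nakazawa, \emph{Geometric
triangulations and the Teichm\"uller TQFT volume conjecture for twist knots}, Quantum Topol.
\textbf{14} (2023).

\bibitem[BD]{BD} S.~Bettin and S.~Drappeau, \emph{Modularity and value distribution of
quantum invariants of hyperbolic knots}, arXiv:1905.02045.

\bibitem[BL]{BL} F.~Bonahon and X.~Liu, \emph{Representations of the quantum Teichm\"uller
space and invariants of surface diffeomorphisms}, Geom. Topol. \textbf{11} (2007), 889--937.

\bibitem[BWY1]{BWY1} F.~Bonahon, H.~Wong and T.~Yang, \emph{Asymptotics of quantum
invariants of surface diffeomorphisms I: conjecture and algebraic computations},
arXiv:2112.12852.

\bibitem[BWY2]{BWY2} F.~Bonahon, H.~Wong and T.~Yang, \emph{Asymptotics of quantum
invariants of surface diffeomorphisms II: the figure-eight knot complement},
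arXiv:2203.05730.

\bibitem[DG]{DG} T.~Dimofte and S.~Garoufalidis, \emph{Quantum modularity and complex
Chern--Simons theory}, Commun. Number Theory Phys. \textbf{12} (2018), 1--52.

\bibitem[Fa]{Fa} L.~Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group},
Lett. Math. Phys. \textbf{34} (1995), 249--254.

\bibitem[FG]{FG} D.~Futer and F.~Gu\'eritaud, \emph{From angled triangulations to hyperbolic
structures}, Contemp. Math. \textbf{541} (2011), 159--182.

\bibitem[GK]{GK} S.~Garoufalidis and R.~Kashaev, \emph{Evaluation of state integrals at
rational points}, Commun. Number Theory Phys. \textbf{9} (2015), 549--582.

\bibitem[GY1]{GY1} S.~Garoufalidis and T.~Yu, \emph{On the Bonahon--Wong--Yang invariants of
pseudo-Anosov maps}, arXiv:2501.00250.

\bibitem[GY2]{GY2} S.~Garoufalidis and T.~Yu, \emph{A relation between the
Baseilhac--Benedetti and the Bonahon--Liu--Wong--Yang invariants}, arXiv:2601.03554.

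\bibitem[GZ]{GZ} S.~Garoufalidis and D.~Zagier, \emph{Knots, perturbative series and quantum
modularity}, SIGMA \textbf{20} (2024), 055.

\bibitem[Ge]{Ge} H.~Ge, \emph{Geometric ideal triangulations of hyperbolic 3-manifolds},
arXiv:2609.27635.

\bibitem[Luo]{Luo} F.~Luo, \emph{Volume optimization, normal surfaces and Thurston's
equation on triangulated 3-manifolds}, arXiv:0903.1138.

\bibitem[Ne]{Ne} W.~Neumann, \emph{Combinatorics of triangulations and the Chern--Simons
invariant for hyperbolic 3-manifolds}, Topology '90, de Gruyter, 1992, 243--271.

\bibitem[NZ]{NZ} W.~Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds},
Topology \textbf{24} (1985), 307--332.

\bibitem[Pa]{Pa} T.~Pandey, \emph{The Bonahon--Wong--Yang volume conjecture for the
four-puncture sphere}, arXiv:2311.13151.

\bibitem[PW]{PW} T.~Pandey and K.~H. Wong, \emph{Generalized Bonahon--Wong--Yang volume
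conjecture of quantum invariants of surface diffeomorphisms I: the figure eight knot
complement}, arXiv:2402.04483.

\end{thebibliography}
\end{document}
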